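\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\G}{\Gamma}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\title{Quasisymmetrically invariant measure classes\\ on boundaries of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

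\maketitle

\begin{abstract}
For a hyperbolic group whose boundary is connected and has no local cut points, we construct a non-atomic measure on the boundary whose null sets are preserved by every quasisymmetric homeomorphism. This answers a question of Kleiner. No Poincar\'e inequality or Loewner property is assumed. When the boundary is a Loewner space, we recover the class of the Hausdorff measure. It follows that a one-ended hyperbolic group has a quasisymmetrically invariant measure class on its boundary if and only if it is not virtually Fuchsian.

\vspace*{2mm}\noindent 2020 Mathematics Subject Classification: 20F67, 30L10, 31E05, 46E36.

\vspace*{2mm}\noindent Keywords and Phrases: hyperbolic groups, quasisymmetric maps, absolute continuity, energy measures.
\end{abstract}

\tableofcontents

\section{Introduction}

Quasi-isometries of a hyperbolic group correspond to quasisymmetric homeomorphisms of its boundary. Since Mostow \cite{mostow}, many rigidity theorems have been proved by showing that these homeomorphisms are more regular than their definition suggests. The first step is usually absolute continuity. It holds on round spheres of dimension at least $2$ (see \cite{gehring}) and it fails on the circle \cite{beurling-ahlfors}.

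Heinonen and Koskela \cite{heinonen-koskela} extended absolute continuity to Ahlfors $Q$-regular $Q$-Loewner spaces with $Q>1$. Their theorem applies to the boundary of a hyperbolic group whenever its Ahlfors regular conformal dimension is greater than $1$ and is attained \cite{bonk-kleiner}. It is one of the ingredients in the rigidity of Fuchsian buildings \cite{bourdon-pajot-rigidity}. However, many boundaries are not quasisymmetric to a Loewner space, and some do not even have the combinatorial Loewner property \cite{bourdon-pajot-besov,bourdon-kleiner}. For these there is no distinguished metric, and it is not clear which measure to consider.

Kleiner asked the following question, recorded in the problem list \cite{kapovich}: if the boundary of a hyperbolic group is connected and has no local cut points, does it carry a natural measure class that is invariant under quasisymmetric homeomorphisms? The hypothesis means that the group is one-ended, is not virtually Fuchsian and does not split over a two-ended subgroup \cite{bowditch}. Any countable group of homeomorphisms preserves some measure class, so the difficulty is to treat all quasisymmetric homeomorphisms at once without knowing what they are. We give a positive answer.

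\begin{thm}[Theorem \ref{main} below]\label{intro-main}
Let $\G$ be a hyperbolic group whose boundary is non-empty, connected and without local cut points. There is a non-atomic Borel probability measure $\sigma_\G$ of full support on $\partial\G$ such that $F_*\sigma_\G$ is equivalent to $\sigma_\G$ for every quasisymmetric homeomorphism $F$ of $\partial\G$.
\end{thm}

The construction uses three parameters: an ultrafilter on $\N$, an exponent $a>1$ close to $1$ and a large exponent $b$. Once they are fixed, the class of $\sigma_\G$ is natural in the functorial sense: every quasisymmetric homeomorphism $\partial\G\to\partial\G'$ sends it to the class of $\sigma_{\G'}$. We do not know whether it is independent of the parameters in general. It is independent of them in the setting of Heinonen and Koskela, where we find the expected class.

\begin{prop}[Proposition \ref{loewner} below]
If $\partial\G$ is quasisymmetric to an Ahlfors $Q$-regular $Q$-Loewner space, then $\sigma_\G$ is equivalent to the $Q$-dimensional Hausdorff measure of this space.
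\end{prop}

Together with Bowditch's description of local cut points, Theorem \ref{intro-main} shows that the circle is the only connected boundary without an invariant measure class.

\begin{cor}[Corollary \ref{one-ended} below]
Let $\G$ be a one-ended hyperbolic group. There is a Borel probability measure on $\partial\G$ whose class is invariant under all quasisymmetric homeomorphisms if and only if $\G$ is not virtually Fuchsian.
\end{cor}

We obtain $\sigma_\G$ from the energy measures of a substitute for the conformally invariant Sobolev space. Sobolev spaces on fractals have been constructed by Kigami \cite{kigami} and by Murugan and Shimizu \cite{murugan-shimizu}. The relation between their energy measures and conformal dimension is studied in \cite{murugan-shimizu,anttila}. These constructions rely on matching upper and lower bounds for discrete capacities, such as the combinatorial Loewner property, and we do not have such bounds.

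We start instead from the Besov spaces of Bourdon and Pajot \cite{bourdon-pajot-besov}, in the Orlicz form considered by Carrasco Piaggio \cite{carrasco}. We renormalize their energies so that they concentrate at small scales, in the spirit of \cite{bbm,bonk-saksman}. The normalizing constant is the least energy needed to separate two large continua in an annulus, so lower bounds hold by definition. Two problems then remain. First, the limit energy is a priori finite only on functions defined on a small ball, and there are no cut-off functions with which to extend them. We solve this by showing that a local function and a well-chosen translate of it cut each other off. Second, functions of finite energy need not separate points, so we only get an invariant measure class on a quotient of the boundary. We lift it to the boundary by solving a convex minimization problem.

Section 2 collects facts on boundaries and proves that level sets of continuous functions are large. Section 3 defines the renormalized energy and produces a local function of finite energy, and Section 4 makes it global. Section 5 constructs the measure class on the quotient. Section 6 lifts it and proves the three statements above.

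\medskip
\textbf{Conventions.} Except in Corollary \ref{one-ended}, $\G$ is a hyperbolic group whose boundary $Z=\partial\G$ is non-empty, connected and without local cut points. The same holds for $\G'$, and the objects attached to $\G'$ carry a prime. Balls are open. We write $u\lesssim v$ if $u\le Cv$ for a constant $C$ independent of the running variables, and $u\asymp v$ if $u\lesssim v\lesssim u$. We fix a non-principal ultrafilter $\omega$ on $\N$, and ``for most $n$'' means for all $n$ in some element of $\omega$.

\section{Boundaries without local cut points}

This section fixes a family of connected sets that covers $Z$ at every scale and describes its behaviour under quasisymmetric maps. It ends with a lower bound for the size of level sets. For background on hyperbolic groups we refer to \cite{ghys-harpe}.

\subsection{Visual metric and cells}

We rescale a word length $|\cdot|$ on $\G$ so that generators have length at most $1$ and $Z$ carries a metric with $d(\xi,\xi')\asymp e^{-(\xi|\xi')}$ and $\diam Z=1$. This metric is doubling. For integers $k\ge0$ put $\G_k=\{x\in\G:\ k\le|x|<k+1\}$, and fix $D$ such that $\#\G_k\lesssim e^{Dk}$.

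The topological hypothesis enters through the fact that $Z$ is annularly linearly connected \cite[proof of Corollary 1.2]{mackay}. Thus there is $L\ge2$ such that, for all $z\in Z$ and $r>0$:
\begin{itemize}
\item[(L1)] the ball $B(z,r)$ lies in a connected subset of $B(z,Lr)$;
\item[(L2)] any two points of $\{r\le d(z,\cdot)\le 2r\}$ are joined by an arc in $\{r/L\le d(z,\cdot)\le 2Lr\}$.
\end{itemize}
In particular, components of open sets are open and arcwise connected. If a homeomorphism $g$ of $Z$ satisfies $d(gz,g\xi)\ge\lambda\,d(z,\xi)$ whenever $d(z,\xi)\le r$, then
\begin{equation}\label{ball}
gB(z,r)\supset B(gz,\lambda r/L).
\end{equation}
Indeed, by (L1) the right-hand side lies in a connected set that misses the boundary of $gB(z,r)$.

For $x\in\G$ choose $x^+\in Z$ with $(x|x^+)\ge|x|-C$, where $C$ is independent of $x$. Fix a large constant $R>1$. The \emph{cell} $S_x$ is the component of $B(x^+,LRe^{-|x|})$ containing $x^+$. It is open and connected, it contains $B(x^+,Re^{-|x|})$, and $\diam S_x\asymp e^{-|x|}$. Note that $S_1=Z$. The following properties hold for every $\Lambda\ge1$, with constants depending on $\Lambda$.
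\begin{itemize}
\item[(C1)] For all $z\in Z$ and $k\ge0$ there is $x\in\G_k$ with $B(z,e^{-k})\subset S_x$.
\item[(C2)] For all $z$ and $r$, the number of $x$ with $x^+\in B(z,\Lambda r)$ and $r/\Lambda\le e^{-|x|}\le\Lambda r$ is bounded.
\item[(C3)] For $\xi,\xi'\in B(x^+,\Lambda e^{-|x|})$ we have $d(x^{-1}\xi,x^{-1}\xi')\asymp e^{|x|}d(\xi,\xi')$.
\item[(C4)] If $d(\xi,(x^{-1})^+)\ge1/\Lambda$, then $d(x\xi,x^+)\lesssim e^{-|x|}$.
\end{itemize}
For (C1), take $x$ on a geodesic ray from $1$ to $z$. The elements in (C2) lie at bounded distance from one point of this ray. Properties (C3) and (C4) come from the identities
\[
(x^{-1}\xi|x^{-1}\xi')=(\xi|\xi')+|x|-(x|\xi)-(x|\xi'),\qquad (x|x\xi)=|x|-(x^{-1}|\xi),
\]
which hold up to bounded errors.

If $f$ is a real function whose domain contains $S_x$, we set
\[
\nabla f(x)=\osc(f,S_x)=\sup_{S_x}f-\inf_{S_x}f .
\]

\subsection{Quasisymmetric maps}

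Let $\eta$ be a homeomorphism of $[0,\infty)$. An embedding $F$ is \emph{$\eta$-quasisymmetric} if $d(\xi,\xi')\le t\,d(\xi,\xi'')$ implies $d(F\xi,F\xi')\le\eta(t)\,d(F\xi,F\xi'')$. The inverse of a quasisymmetric homeomorphism is quasisymmetric. Each element of $\G$ acts on $Z$ by a bi-Lipschitz, hence quasisymmetric, homeomorphism.

\begin{lem}\label{cells}
Let $U\subset Z$ be open and let $F:U\to Z'$ be an $\eta$-quasisymmetric embedding. For each $x$ with $S_x\subset U$ there is $x_F\in\G'$ with $F(S_x)\subset S_{x_F}$ and $\diam S_{x_F}\lesssim\diam F(S_x)$. The multiplicity of the map $x\mapsto x_F$ is bounded in terms of $\eta$.
\end{lem}

\begin{proof}
The element $x_F$ is given by (C1). Suppose that $x_F=y_F$ and let $B=S_x\cup S_y$. By \cite[Proposition 10.8]{heinonen},
\[
1\lesssim\frac{\diam F(S_x)}{\diam F(B)}\le\eta\Big(\frac{2\diam S_x}{\diam B}\Big).
\]
So $\diam S_x\asymp\diam B$, and likewise $\diam S_y\asymp\diam B$. We conclude by (C2).
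\end{proof}

\subsection{Size of level sets}

The next lemma is a counterpart, for separating sets, of Mackay's construction of Cantor families of arcs \cite{mackay}.

\begin{lem}\label{level}
There is $\kappa>0$ with the following property. Let $h$ be continuous on $B(z,3Lr)$, and let $E_0,E_1\subset B(z,r)$ be continua of diameter at least $\delta r$, where $0<\delta\le1$. Suppose that $h<\tau$ on $E_0$ and $h>\tau$ on $E_1$. Then, for $0<s\le1$, the set $\{h=\tau\}\cap B(z,2Lr)$ contains at least $c(\delta)s^{-\kappa}$ points at mutual distance at least $sr$, where $c(\delta)>0$.
\end{lem}

\begin{proof}
Put $B=B(z,3Lr)$. Let $W_0$ be the component of $\{h<\tau\}$ containing $E_0$, and let $W_1$ be the component of $B\setminus\overline{W_0}$ containing $E_1$. The set $K=B\cap\partial W_1$ is contained in $\partial W_0$, so $h=\tau$ on $K$. By (L1), $K$ contains a point $p_0\in B(z,Lr)$.

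Let $p\in K\cap B(z,2Lr)$ and $t\le t_0:=\delta r/8L$. The connected sets $W_0$ and $W_1$ accumulate at $p$ and have diameter greater than $2t$, so both meet $\{d(p,\cdot)=t\}$. By (L2) they are joined by an arc in $\{t/L\le d(p,\cdot)\le 2Lt\}\subset B$, and this arc meets $K$.

Put $t_j=t_0(16L^2)^{-j}$. Starting from $\{p_0\}$, at step $j=0,1,\dots$ give each point already chosen a companion in $K$ at distance between $t_j/L$ and $2Lt_j$. We have $\sum_{i>j}2Lt_i\le t_j/4L$. So after step $j$ we have $2^{j+1}$ points of $K\cap B(p_0,r)$ at mutual distance at least $t_j/2L$. The lemma follows with $\kappa=\log2/\log(16L^2)$.
\end{proof}

\begin{cor}\label{growth}
Let $h$ be continuous on $B=B(z,3Lr)$ and non-constant on $B(z,r)$. Then, for large $k$,
\[
\sum_{x\in\G_k,\ S_x\subset B}\nabla h(x)\gtrsim e^{\kappa k},
\]
with a constant depending on $h$. If $p\ge1$ and $(p-1)D<p\kappa$, then $\sum_{S_x\subset B}\nabla h(x)^p=\infty$.
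\end{cor}

\begin{proof}
Choose non-degenerate continua $E_0,E_1\subset B(z,r)$ with $\max_{E_0}h<\min_{E_1}h$, and let $\tau$ lie strictly between these numbers. By Lemma \ref{level}, (C1) and the doubling property, $\tau\in h(S_x)$ for $\gtrsim e^{\kappa k}$ of the cells in the sum. Integrating in $\tau$ gives the first assertion. The second follows from H\"older's inequality and $\#\G_k\lesssim e^{Dk}$.
\end{proof}

\section{Renormalized energy}

We now define the energy and its normalization. The goal of this section is to show that the renormalized energy is positive on non-constant functions, and finite on some non-constant function defined on a ball.

Fix exponents $a$ and $b$ such that
\begin{equation}\label{admissible}
a>1,\qquad (a-1)D<a\kappa,\qquad b>\max(a,D),
\end{equation}
and put $\beta=2b+1$. When two groups are involved, we take the same $a$ and $b$ for both. Let $\varphi(t)=\int_0^t\min(s^{a-1},s^{b-1})\,ds$. This function is convex and increasing, $\varphi(t)\le\min(t^a,t^b)$, and
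\begin{equation}\label{scaling}
\lambda^a\varphi(t)\le\varphi(\lambda t)\le\lambda^b\varphi(t)\qquad(\lambda\ge1).
\end{equation}
For $n\ge1$, an open set $U\subset Z$ and $f:U\to\R$, we set
\[
\Phi_n(f,U)=\sum_{S_x\subset U}\varphi\big(n\nabla f(x)\big),\qquad \Phi_n(f)=\Phi_n(f,Z).
\]
This is finite for Lipschitz functions because $b>D$. If it is finite, then $f$ is continuous by (C1).

\subsection{Monotone functions}

We use a variant of Lebesgue's notion of monotone function.

\begin{defn}
Let $0<\rho\le1$. A continuous function $f:U\to\R$ is \emph{$\rho$-monotone} if no component of a set $\{f>t\}$ or $\{f<t\}$ has both diameter less than $\rho$ and compact closure in $U$. It is \emph{monotone} if it is $1$-monotone.
\end{defn}

\begin{lem}\label{minimizer}
Let $E_0,E_1\subset U$ be disjoint continua of diameter at least $\rho$. Among the functions with $f\le0$ on $E_0$ and $f\ge1$ on $E_1$, the energy $\Phi_n(\cdot,U)$ has a minimizer which takes values in $[0,1]$ and is $\rho$-monotone.
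\end{lem}

\begin{proof}
Truncation does not increase the energy, so there is a minimizing sequence with values in $[0,1]$. Its pointwise limit $f$ along $\omega$ is a minimizer, because each $\nabla f(x)$ is lower semicontinuous under pointwise limits. It has finite energy, so it is continuous.

Suppose that a component $V$ of $\{f>t\}$ has diameter less than $\rho$ and compact closure in $U$. Then $\partial V\ne\emptyset$ and $f=t$ on $\partial V$, so $0\le t<1$. Thus $V$ misses $E_0$. It also misses $E_1$, since otherwise it would contain $E_1$. Replace $f$ by $t$ on $V$. A cell that meets $V$ is contained in $V$ or meets $\partial V$, so no $\nabla f(x)$ increases. Since $f$ was not constant on $V$, one of them decreases, which contradicts minimality. The sets $\{f<t\}$ are treated in the same way.
\end{proof}

\subsection{The normalization}

Put $M=4L$ and $A(z,r)=\{r/M<d(z,\cdot)<Mr\}$.

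\begin{defn}
The number $N(n)$ is the infimum of $\Phi_n(f,A(z,r))$ over all $z$, $r$ and $f$ for which there are continua $E_0,E_1\subset\{r\le d(z,\cdot)\le2r\}$ of diameter at least $r/4$ with $f\le0$ on $E_0$ and $f\ge1$ on $E_1$.
\end{defn}

This infimum is finite: take for $E_0$ and $E_1$ disjoint subarcs of an arc crossing the annulus. Any $E_0$ and $E_1$ as in the definition are joined by an arc as in (L2). For $c>0$, this arc is covered by a bounded number of balls of radius $cr$ centered on it. So there is $c'=c'(c)>0$ such that, for every $f$ as in the definition,
\begin{equation}\label{jump}
\osc(f,B(\xi,cr))\ge c'\quad\text{for some $\xi$ with } r/L\le d(z,\xi)\le2Lr.
\end{equation}
If $c$ is small, this ball lies in a cell contained in $A(z,r)$. Hence $N(n)>0$.

The next estimate plays the role of the Courant--Lebesgue lemma.

\begin{lem}\label{courant}
Let $f:U\to[0,1]$ be $\rho$-monotone and let $j\ge1$. Suppose that the closure of $B=B(z,M^{2j}r)$ lies in $U$ and that $2M^{2j}r<\rho$. Then
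\[
\Phi_n(f,B)\ge j\,\osc(f,B(z,r))^b\,N(n).
\]
\end{lem}

\begin{proof}
Let $t<t'$ lie strictly between the infimum and the supremum of $f$ on $B(z,r)$. Choose components of $\{f<t\}$ and $\{f>t'\}$ that meet $B(z,r)$. By monotonicity they are not contained in $B$. So for $r_i=M^{2i-1}r$, $1\le i\le j$, each of them contains an arc that crosses $\{r_i\le d(z,\cdot)\le2r_i\}$ and stays in it. The definition of $N(n)$ and \eqref{scaling} give $\Phi_n(f,A(z,r_i))\ge(t'-t)^bN(n)$. The annuli $A(z,r_i)$ are disjoint subsets of $B$, so we can add these inequalities.
\end{proof}

\begin{defn}
An \emph{approximation} of $f\in C(Z)$ is a sequence $f_n\in C(Z)$ with $\lim_\omega\|f_n-f\|_\infty=0$. The \emph{renormalized energy} of $f$ is
\[
\E(f)=\inf\ \lim_\omega\frac{\Phi_n(f_n)}{N(n)},
\]
where the infimum is over all approximations. We set $\F=\{f\in C(Z):\ \E(f)<\infty,\ \nabla f\in\ell^\beta(\G)\}$.
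\end{defn}

Thus $\E$ is a variational limit in the sense of De Giorgi \cite{dalmaso}. By \eqref{scaling}, $\F$ is a vector space containing the constants, and it is stable under composition with Lipschitz functions $\R\to\R$. In particular it is a lattice.

\begin{prop}\label{positive}
If $f\in C(Z)$ is not constant, then $\E(f)>0$.
\end{prop}

\begin{proof}
Choose continua $E_0,E_1$ of diameter at least $\rho>0$, and numbers $t\in\R$ and $0<s\le1$, such that $f<t$ on $E_0$ and $f>t+s$ on $E_1$. If $(f_n)$ is an approximation of $f$, then $f_n$ satisfies the same inequalities for most $n$. For these $n$ we have $\Phi_n(f_n)\ge s^b\Phi_n(u_n)$, where $u_n$ is the minimizer given by Lemma \ref{minimizer} with $U=Z$. Since $Z$ is connected, $u_n$ has oscillation at least $c(\rho)>0$ on some ball of radius $\rho/3M^2$. Lemma \ref{courant} with $j=1$ gives $\Phi_n(u_n)\ge c(\rho)^bN(n)$.
\end{proof}

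\subsection{A local function of finite energy}

\begin{prop}\label{local}
There are a ball $\Omega=B(\zeta,6Lr_0)$ of diameter less than $1$ and continuous functions $h_n:\Omega\to[0,1]$ converging uniformly along $\omega$ to a function $h$, such that:
\begin{itemize}
\item[(i)] $\lim_\omega\Phi_n(h_n,\Omega)/N(n)<\infty$;
\item[(ii)] $h$ is monotone and is not constant on $B(\zeta,r_0)$;
\item[(iii)] $\sum_{S_x\subset\Omega}\nabla h(x)^\beta<\infty$.
\end{itemize}
\end{prop}

\begin{proof}
By Lemma \ref{minimizer}, there are $(s_n/4)$-monotone functions $f_n:A(z_n,s_n)\to[0,1]$ as in the definition of $N(n)$, with energy at most $2N(n)$. Put $R_n=s_n/10L$ and let $c>0$ be a small constant to be chosen. By \eqref{jump} there are points $\xi_n$ such that $\osc(f_n,B(\xi_n,cR_n))$ is bounded below by a positive constant. Moreover, the closed ball $B_n$ of center $\xi_n$ and radius $R_n$ lies in $A(z_n,s_n)$ and has diameter less than $s_n/4$.

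By (C1) and (C3), some $g_n\in\G$ multiplies distances on $B_n$ by a factor $\asymp1/R_n$. Let $\zeta=\lim_\omega g_n\xi_n$. By \eqref{ball} and Lemma \ref{cells}, there is $r_1\in(0,1/2)$, independent of $c$, with the following property for most $n$. The map $g_n^{-1}$ sends $U=B(\zeta,r_1)$ into $B_n$, and the cells which Lemma \ref{cells} associates with the cells in $U$ also lie in $B_n$. For these $n$, the function $h_n=f_n\circ g_n^{-1}$ is monotone on $U$ and $\Phi_n(h_n,U)\lesssim N(n)$. For the other $n$ we put $h_n=0$. Set $r_0=r_1/12L$, so that $\Omega=B(\zeta,r_1/2)$ and (i) holds. We choose $c$ so small that $g_nB(\xi_n,cR_n)\subset B(\zeta,r_0)$ for most $n$.

For $z\in\Omega$ and small $r$, Lemma \ref{courant} gives
\begin{equation}\label{modulus}
\osc(h_n,B(z,r))^b\lesssim1/\log(1/r).
\end{equation}
By the Arzel\`a--Ascoli theorem, $h_n$ converges along $\omega$, uniformly on $\Omega$, to a function $h$. It is not constant on $B(\zeta,r_0)$. Suppose that a component $V$ of $\{h>t\}$ has compact closure in $\Omega$. Then, for small $\eps>0$ and most $n$, it contains a component of $\{h_n>t+\eps\}$, which is impossible. The same applies to $\{h<t\}$, so (ii) holds.

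Finally, let $0<s<1$ and consider the $x\in\G_k$ with $S_x\subset\Omega$ and $\nabla h(x)>s$. By \eqref{modulus}, they exist only if $k\lesssim s^{-b}$. If $k$ exceeds a fixed constant, Lemma \ref{courant} with $j=1$ gives $\Phi_n(h_n,B(x^+,Ce^{-k}))\ge s^bN(n)$ for each such $x$ and most $n$. These balls have bounded overlap by (C2), so there are $\lesssim s^{-b}$ such $x$ in $\G_k$. Altogether $\nabla h$ exceeds $s$ on $\lesssim s^{-2b}$ cells. This implies (iii), because $\beta>2b$.
\end{proof}

The next corollary shows that each single cell is negligible after renormalization.

\begin{cor}\label{escape}
We have $\lim_\omega n^a/N(n)=0$.
\end{cor}

\begin{proof}
For each cell in $\Omega$ we have $\lim_\omega n^{-a}\varphi(n\nabla h_n(x))=\nabla h(x)^a/a$. Hence
\[
\sum_{S_x\subset\Omega}\nabla h(x)^a\lesssim\lim_\omega N(n)/n^a .
\]
The left-hand side is infinite by Corollary \ref{growth} and \eqref{admissible}.
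\end{proof}

\section{Global functions of finite energy}

In this section we prove that $\F$ contains a non-constant function. We keep the notation of Proposition \ref{local} and put $K=Z\setminus\Omega$, a non-empty compact set. We cannot simply multiply $h$ by a Lipschitz cut-off function, since the latter may have infinite renormalized energy. We use a translate of $h$ instead.

\subsection{Finding a suitable translate}

We need the rapid decay property of hyperbolic groups \cite{jolissaint,harpe}: there is $s_0$ such that
\begin{equation}\label{RD}
\|u*v\|_2\lesssim(1+r)^{s_0}\|u\|_2\|v\|_2
\end{equation}
for all $u,v\in\ell^2(\G)$ with $u$ supported in $\{|x|\le r\}$.

\begin{prop}\label{translate}
There are $\gamma\in\G$ and $z\in\Omega\cap\gamma\Omega$ such that $\gamma K\subset\Omega$, $\gamma^{-1}K\subset\Omega$, and
\[
h(z)\notin h(\gamma K),\qquad h(\gamma^{-1}z)\notin h(\gamma^{-1}K).
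\]
\end{prop}

\begin{proof}
We will find many cells on which $h$ has the same rough shape. The element $\gamma$ will move one of them to another.

\smallskip\noindent\emph{Step 1: choice of a scale and an amplitude.}
Put $\alpha=\kappa/2$ and fix $\eps>0$ with
\begin{equation}\label{eps}
3\eps/2+9D\eps/\alpha<1/2 .
\end{equation}
For $3Lr_0\le r\le5Lr_0$ and $0<t\le1$, let
\[
P_r(t,k)=\#\{x\in\G_k:\ S_x\subset B(\zeta,r),\ \nabla h(x)\ge t\}.
\]
Let $q(r)$ be the infimum of the $q\ge0$ for which $P_r(t,k)\,t^qe^{-\alpha k}$ is bounded in $(t,k)$. It is non-decreasing in $r$. Proposition \ref{local}(iii) gives $P_r(t,k)\lesssim t^{-\beta}$, so $q(r)\le\beta$. Corollary \ref{growth} gives $\int_0^1P_r(t,k)\,dt\gtrsim e^{\kappa k}$ for large $k$, so $q(r)\ge1$.

Choose $r<r'$ with $q(r')<q(r)+\eps$ and write $q=q(r)$. Then
\begin{equation}\label{upper}
P_{r'}(t,k)\lesssim t^{-q-\eps}e^{\alpha k}\qquad\text{for all }(t,k),
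\end{equation}
and there is a sequence of pairs $(t,k)$ along which
\begin{equation}\label{lower}
P_r(t,k)\,t^{q-\eps}e^{-\alpha k}\to\infty .
\end{equation}
Along this sequence $k\to\infty$. Since $P_r(t,k)\lesssim t^{-\beta}$, we also have $k\lesssim\log(1/t)$, and so $t\to0$. From now on $(t,k)$ is a late term of the sequence. We put $m=\lceil(3\eps/\alpha)\log(1/t)\rceil$, so that $e^{\alpha m}\asymp t^{-3\eps}$.

\smallskip\noindent\emph{Step 2: most cells contain three balls with separated values.}
Let $y$ be counted by $P_r(t,k)$, and put $\tau_i(y)=\inf_{S_y}h+it/4$ for $i=1,2,3$. The sets $\{h<\tau_1(y)\}$ and $\{h>\tau_3(y)\}$ meet $S_y$. By monotonicity, each of them contains an arc of diameter at least $e^{-k}$ in a ball $B(y^+,Ce^{-k})$. By Lemma \ref{level}, each level set $\{h=\tau_i(y)\}$ contains $\gtrsim e^{\kappa m}$ points at mutual distance at least $e^{-k-m}$ in $B(y^+,2LCe^{-k})$. Call $y$ \emph{regular} if, for each $i$, one of these points, say $p_i(y)$, satisfies
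\[
\osc\big(h,B(p_i(y),e^{-k-m})\big)<t/20 .
\]
If $y$ is not regular, then by (C1) there are $\gtrsim e^{\kappa m}$ elements $x\in\G_{k+m}$ with $\nabla h(x)\ge t/20$ and $d(x^+,y^+)\lesssim e^{-k}$. Their cells lie in $B(\zeta,r')$ because $k$ is large. By (C2), each $x$ arises from a bounded number of $y$. So by \eqref{upper} the number of non-regular $y$ is at most a constant times
\[
e^{-\kappa m}P_{r'}(t/20,k+m)\lesssim e^{-\alpha m}t^{-q-\eps}e^{\alpha k}\lesssim t^{-q+2\eps}e^{\alpha k}.
\]
By \eqref{lower}, there are at least $t^{-q+\eps}e^{\alpha k}$ regular elements.

\smallskip\noindent\emph{Step 3: many regular cells have the same shape.}
Let $y$ be regular. By (C3) and \eqref{ball}, the set $y^{-1}B(p_i(y),e^{-k-m})$ contains $B(y^{-1}p_i(y),ce^{-m})$, for a constant $c>0$. Partition $Z$ into $\lesssim e^{Dm}$ sets of diameter less than $ce^{-m}$. By the pigeonhole principle, there is a set $\Sigma$ of regular elements with
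\begin{equation}\label{Sigma}
\#\Sigma\gtrsim e^{-3Dm}t^{-q+\eps}e^{\alpha k}\asymp t^{-q+\eps+9D\eps/\alpha}e^{\alpha k},
\end{equation}
such that, for each $i$, the part containing $y^{-1}p_i(y)$ is the same for all $y\in\Sigma$. If $y,w\in\Sigma$ and $\gamma=yw^{-1}$, it follows that
\begin{equation}\label{shape}
\gamma^{-1}p_i(y)\in B(p_i(w),e^{-k-m})\qquad(i=1,2,3).
\end{equation}

\smallskip\noindent\emph{Step 4: choice of $\gamma$.}
Call $\gamma$ \emph{good} if $\gamma K\subset\Omega$ and $\osc(h,\gamma K)<t/20$. Let $T$ be the set of elements of $\Sigma\Sigma^{-1}$ that are not good.

Let $\gamma=yw^{-1}$ with $y,w\in\Sigma$. Then $|\gamma|\le2k+2$ and $(\gamma|y)=(|\gamma|+|y|-|w|)/2\ge|\gamma|/2-1$. Hence $d(\gamma^+,y^+)\lesssim e^{-|\gamma|/2}$, and likewise $d((\gamma^{-1})^+,w^+)\lesssim e^{-|\gamma|/2}$. Suppose that $|\gamma|$ exceeds a suitable constant. Then $(\gamma^{-1})^+$ is at distance at least $r_0$ from $K$, so $\gamma K\subset B(\gamma^+,Ce^{-|\gamma|})$ by (C4). By (C1), this ball lies in a cell $S_x\subset B(\zeta,r')$ with $|x|=|\gamma|+O(1)$. By (C2), each $x$ arises from a bounded number of $\gamma$. If $\gamma\in T$, then $\nabla h(x)\ge t/20$. Therefore
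\[
\#T\lesssim1+\sum_{j\le2k+O(1)}P_{r'}(t/20,j)\lesssim t^{-q-\eps}e^{2\alpha k}.
\]
By \eqref{RD} and \eqref{Sigma}, the proportion of pairs $(y,w)\in\Sigma^2$ with $yw^{-1}\in T$ is
\[
\frac{\langle\one_T*\one_\Sigma,\one_\Sigma\rangle}{(\#\Sigma)^2}\lesssim k^{s_0}\frac{(\#T)^{1/2}}{\#\Sigma}\lesssim k^{s_0}\,t^{\,q/2-3\eps/2-9D\eps/\alpha}.
\]
This tends to $0$, by \eqref{eps} and the bounds $q\ge1$ and $k\lesssim\log(1/t)$. So we can choose $y,w\in\Sigma$ such that $\gamma=yw^{-1}$ and $\gamma^{-1}=wy^{-1}$ are both good.

The three numbers $h(p_i(y))$ are at mutual distance at least $t/4$, so at most one of them lies in $h(\gamma K)$. By \eqref{shape}, the three numbers $h(\gamma^{-1}p_i(y))$ are at mutual distance at least $t/4-t/10$, so at most one of them lies in $h(\gamma^{-1}K)$. We take $z=p_i(y)$ for a remaining index $i$.
\end{proof}

\subsection{Cutting off}

\begin{thm}\label{global}
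The space $\F$ contains a non-constant function.
\end{thm}

\begin{proof}
Let $\gamma$ and $z$ be given by Proposition \ref{translate}. Choose Lipschitz functions $\chi_1,\chi_2:\R\to[0,1]$ with $\chi_1(h(z))=\chi_2(h(\gamma^{-1}z))=1$, which vanish near the compact sets $h(\gamma K)$ and $h(\gamma^{-1}K)$ respectively. Define
\[
f=\min(\chi_1\circ h,\ \chi_2\circ h\circ\gamma^{-1})\ \text{ on }\Omega\cap\gamma\Omega,\qquad f=0\ \text{ on }K\cup\gamma K,
\]
and define $f_n$ from $h_n$ by the same formula. The first term in the minimum vanishes near $\gamma K$ and the second vanishes near $K$. So there is a fixed neighborhood $V$ of $K\cup\gamma K$ on which $f$ and most $f_n$ vanish. We replace the other $f_n$ by $0$. Then $f$ is continuous, $(f_n)$ is an approximation of $f$, and $f$ is not constant because $f(z)=1$.

Write $x'=x_{\gamma^{-1}}$, in the notation of Lemma \ref{cells}. Apart from finitely many exceptions, a cell $S_x$ that is not contained in $V$ satisfies $S_x\subset\Omega\cap\gamma\Omega$ and $S_{x'}\subset\Omega$. For such a cell,
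\[
\nabla f_n(x)\lesssim\nabla h_n(x)+\nabla h_n(x'),\qquad\nabla f(x)\lesssim\nabla h(x)+\nabla h(x').
\]
Thus $\nabla f\in\ell^\beta(\G)$ and $\Phi_n(f_n)\lesssim n^a+\Phi_n(h_n,\Omega)$. Proposition \ref{local} and Corollary \ref{escape} give $\E(f)<\infty$.
\end{proof}

\section{Energy measures}

We attach a measure to each element of $\F$ and show that a single measure dominates all of them. These measures live on the quotient of $Z$ on which $\F$ provides cut-off functions.

Let $\pi:Z\to Y$ be the quotient map that identifies two points when no element of $\F$ separates them. The space $Y$ is compact and metrizable, and we also view elements of $\F$ as functions on $Y$. By the lattice form of the Stone--Weierstrass theorem, $\F$ is dense in $C(Y)$.

\subsection{The energy measure of a function}

Let $(f_n)$ be an approximation with $\lim_\omega\Phi_n(f_n)/N(n)<\infty$. Its \emph{measure} is the weak limit
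\[
\mu[f_n]=\lim_\omega\frac1{N(n)}\sum_{x\in\G}\varphi\big(n\nabla f_n(x)\big)\,\delta_{x^+}
\]
on $Z$. By Corollary \ref{escape}, removing finitely many $x$ from the sum does not change this limit. Consequently, if two approximations agree on an open set for most $n$, then their measures agree on this set. If most $f_n$ are constant on an open set, then $\mu[f_n]$ vanishes there.

\begin{lem}\label{diagonal}
Suppose that $f^j\to f$ uniformly, and that the $f^j$ have approximations whose measures $\mu^j$ converge weakly to $\mu$. Then $f$ has an approximation with measure $\mu$. In particular, $\E$ is lower semicontinuous on $C(Z)$, and the infimum defining $\E(f)$ is attained.
\end{lem}

\begin{proof}
Fix a metric for the weak topology on finite measures. Let $(f^j_n)_n$ be the given approximation of $f^j$, and let $\mu_n^j$ be the measures whose limit defines $\mu^j$. Let $I_j$ be the set of $n\ge j$ such that $f_n^j$ is within $1/j$ of $f^j$ and $\mu_n^j$ is within $1/j$ of $\mu^j$. Then $I_j\in\omega$. For most $n$ there is a largest $j=j(n)$ with $n\in I_j$, and $\lim_\omega j(n)=\infty$. The sequence $f_n^{j(n)}$ is the required approximation. The last assertion follows from the weak compactness of sets of measures of bounded mass.
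\end{proof}

\begin{prop}\label{least}
Let $f\in\F$. Among the measures $\pi_*\mu[f_n]$, where $(f_n)$ is an approximation of $f$, there is a least one. We denote it by $\nu_f$. Its mass is $\E(f)$.
\end{prop}

\begin{proof}
Let $(f_n)$ realize $\E(f)$ and let $(g_n)$ be another approximation of $f$ with finite measure. Put $\nu=\pi_*\mu[f_n]$ and $\tilde\nu=\pi_*\mu[g_n]$. Let $E\subset O\subset Y$, with $E$ compact and $O$ open. Choose an element of $\F$ that is greater than $2$ on $E$ and less than $-1$ outside $O$. Truncating one of its approximations gives functions $\chi_n:Z\to[0,1]$ such that, for most $n$, we have $\Phi_n(\chi_n)\lesssim N(n)$, $\chi_n=1$ on a fixed neighborhood of $\pi^{-1}(E)$, and $\chi_n=0$ on a fixed neighborhood of $\pi^{-1}(Y\setminus O)$.

The functions $u_n=\chi_ng_n+(1-\chi_n)f_n$ form an approximation of $f$, and
\[
\nabla u_n\le\nabla f_n+\nabla g_n+\|f_n-g_n\|_\infty\nabla\chi_n .
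\]
By \eqref{scaling}, the last term contributes nothing in the limit. So $\pi_*\mu[u_n]\le C(\nu+\tilde\nu)$, where $C$ depends only on $b$. Moreover $\pi_*\mu[u_n]$ agrees with $\tilde\nu$ on $E$ and with $\nu$ outside $O$. Its mass is at least $\E(f)=\nu(Y)$, and therefore
\[
\nu(O)\le\tilde\nu(E)+C(\nu+\tilde\nu)(O\setminus E).
\]
Letting $O$ decrease to $E$ gives $\nu(E)\le\tilde\nu(E)$. By regularity, $\nu\le\tilde\nu$.
\end{proof}

The next lemma is the energy image density property, familiar for Dirichlet forms \cite{bouleau-hirsch}.

\begin{lem}\label{density}
For $f\in\F$, the measure $f_*\nu_f$ on $\R$ is absolutely continuous.
\end{lem}

\begin{proof}
Let $E\subset\R$ be a compact null set, and let $O_j$ be open neighborhoods of $E$ whose Lebesgue measure tends to $0$. Put $\chi_j(t)=\int_0^t\one_{\R\setminus O_j}$, and let $(f_n)$ realize $\E(f)$. The measure $\mu[\chi_j\circ f_n]$ is at most $\mu[f_n]$, and it vanishes on $f^{-1}(O_j)$. So $\E(\chi_j\circ f)\le\E(f)-f_*\nu_f(E)$. Since $\chi_j\circ f\to f$ uniformly, lower semicontinuity gives $f_*\nu_f(E)=0$.
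\end{proof}

\subsection{A dominating measure}

The measure below is a minimal energy-dominant measure in the terminology of Hino \cite{hino}. Its existence is the step that reduces uncountably many maps to countably many functions, and it requires $a>1$.

\begin{prop}\label{dominant}
There is a probability measure $\theta$ on $Y$ such that a Borel set is $\theta$-null if and only if it is $\nu_f$-null for every $f\in\F$, and such that
\begin{equation}\label{summable}
\sum_{x\in\G}\theta(\pi S_x)^\beta<\infty .
\end{equation}
\end{prop}

\begin{proof}
The set $\{(f,\E(f)):f\in\F\}$ lies in the separable metric space $C(Z)\times\R$. So there is a countable set $\mathcal D\subset\F$ such that each $f\in\F$ is a uniform limit of elements $f^j\in\mathcal D$ with $\E(f^j)\to\E(f)$.

Let $E$ be a Borel set that is $\nu_g$-null for all $g\in\mathcal D$, and let $f$ and $f^j$ be as above. By convexity and \eqref{scaling},
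\[
\varphi\Big(\frac{s+t}2\Big)\le\frac34\varphi\Big(\frac{2s}3\Big)+\frac14\varphi(2t)\le\Big(\frac12-\delta\Big)\varphi(s)+2^b\varphi(t),\qquad\delta=\frac{1-(2/3)^{a-1}}2>0 .
\]
Average two approximations realizing $\E(f)$ and $\E(f^j)$. The image in $Y$ of the resulting measure is at most $(\nu_f+\nu_{f^j})/2$, and it is also at most $(\frac12-\delta)\nu_f+2^b\nu_{f^j}$. We use the second bound on $E$ and the first one elsewhere, and get
\[
\E\Big(\frac{f+f^j}2\Big)\le\frac{\E(f)+\E(f^j)}2-\delta\,\nu_f(E).
\]
Letting $j\to\infty$, lower semicontinuity gives $\nu_f(E)=0$.

By Lemma \ref{density}, each $\nu_g$ is a countable sum of measures $\lambda$ such that $g_*\lambda$ has bounded density. For such a measure, $\lambda(\pi S_x)\le C_\lambda\nabla g(x)$, so $x\mapsto\lambda(\pi S_x)$ belongs to $\ell^\beta(\G)$. Let $\theta$ be a combination of all these measures, for $g\in\mathcal D$, with positive coefficients that decrease fast enough for $\theta$ to be finite and for \eqref{summable} to hold. It is non-zero by Theorem \ref{global} and Proposition \ref{positive}, so we can normalize it.
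\end{proof}

\begin{prop}\label{quotient}
A quasisymmetric homeomorphism $F:Z\to Z'$ induces a homeomorphism $\bar F:Y\to Y'$, and $\bar F_*\theta$ is equivalent to $\theta'$.
\end{prop}

\begin{proof}
For $f\in C(Z')$ we have $\nabla(f\circ F)(x)\le\nabla f(x_F)$. So $\Phi_n(f\circ F)\lesssim\Phi'_n(f)$ by Lemma \ref{cells}. Apply this to an optimal approximation of a non-constant element of $\F'$. Proposition \ref{positive} then gives $N(n)\lesssim N'(n)$ for most $n$. By symmetry, $N(n)\asymp N'(n)$ for most $n$. It follows that $f\mapsto f\circ F$ is a bijection from $\F'$ to $\F$, so $F$ induces a homeomorphism $\bar F$.

Since $d(Fx^+,(x_F)^+)\to0$ as $|x|\to\infty$, we also have $F_*\mu[f_n\circ F]\lesssim\mu[f_n]$ for every approximation $(f_n)$ of $f\in\F'$ with finite measure. Proposition \ref{least} gives $\bar F_*\nu_{f\circ F}\lesssim\nu_f$. Hence $\bar F_*\theta\ll\theta'$, and we conclude by symmetry.
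\end{proof}

\section{The invariant measure class on the boundary}

If $\F$ separates points, Proposition \ref{quotient} already gives an invariant measure class on $Z$. In general, $\theta$ may charge the set of non-trivial fibers of $\pi$, and we have to distribute it along these fibers in an invariant way. We do this first, and then turn to the applications.

\subsection{Lifting the measure}

Put $\psi(t)=\min(1,t^{\beta-1})$, $g(t)=t\psi(t)=\min(t,t^\beta)$ and $\Psi(t)=\int_0^t\psi$. For a bounded Borel function $u\ge0$ on $Y$ and $x\in\G$, let
\[
m_u(x)=\int_{\pi S_x}u\,d\theta .
\]
By \eqref{summable}, the sums $\sum_xg(m_u(x))$ and $\sum_x\Psi(m_u(x))$ are finite. The next lemma produces a density for which all fibers make the same contribution to the first sum. Its proof uses the logarithmic utility of Eisenberg and Gale \cite{eisenberg-gale}, known in network theory as proportional fairness \cite{kelly}.

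\begin{lem}\label{fair}
For every large $n$ there is a bounded Borel function $u_n>0$ on $Y$ such that, $\theta$-almost everywhere,
\[
u_n\ell_n=n\quad\text{and}\quad\ell_n\ge1,\qquad\text{where }\ \ell_n(y)=\sum_{x:\ y\in\pi S_x}\psi\big(m_{u_n}(x)\big).
\]
\end{lem}

\begin{proof}
Consider
\[
J(u)=\frac1n\sum_{x\in\G}\Psi(m_u(x))-\int\log u\,d\theta
\]
on the weakly compact convex set $\{0\le u\le2n\}\subset L^2(\theta)$. This functional is convex, and it is lower semicontinuous by Fatou's lemma. So it has a minimizer $u=u_n$. For large $n$, the constant function $e$ has $J(e)<0$. Hence $\int\log u\,d\theta>0$, so $u>0$ almost everywhere and $\int u\,d\theta>1$. Since $S_1=Z$, this gives $\ell_n\ge1$.

For a Borel set $E$, the derivative of $s\mapsto J((1+s\one_E)u)$ at $s=0$ is
\[
\frac1n\int_Eu\ell_n\,d\theta-\theta(E).
\]
Small negative values of $s$ are allowed, so $u\ell_n\le n$ almost everywhere. In particular $u\le n$. Then small positive values of $s$ are allowed too, and equality follows.
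\end{proof}

Write $m_n=m_{u_n}$. For every bounded Borel function $w\ge0$, Lemma \ref{fair} gives
\begin{equation}\label{identity}
\int\frac w{u_n}\,d\theta=\frac1n\int w\ell_n\,d\theta=\frac1n\sum_{x\in\G}\psi(m_n(x))\,m_w(x).
\end{equation}
Taking $w=u_n$ we get $\sum_xg(m_n(x))=n$. Since $\psi(s)t\le g(s)+g(t)$, it follows that
\begin{equation}\label{stability}
\int\frac w{u_n}\,d\theta\le1+\frac1n\sum_{x\in\G}g(m_w(x)).
\end{equation}

\begin{defn}
The probability measure $\sigma_\G$ on $Z$ is the weak limit
\[
\sigma_\G=\lim_\omega\frac1n\sum_{x\in\G}g(m_n(x))\,\delta_{x^+}.
\]
\end{defn}

\begin{lem}\label{lift}
For each $x\in\G$ we have $g(m_n(x))/n\to0$. Moreover $\pi_*\sigma_\G=\theta$.
\end{lem}

\begin{proof}
Applying \eqref{stability} to arbitrarily large constants $w$ shows that $\int u_n^{-1}d\theta\to0$. By the Cauchy--Schwarz inequality, $m_n(x)\to\infty$ whenever $\theta(\pi S_x)>0$. Almost every $y$ lies in infinitely many such sets $\pi S_x$, so $\ell_n\to\infty$ almost everywhere. By dominated convergence,
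\[
\frac{g(m_n(x))}n\le\frac1n\int u_n\,d\theta=\int\frac{d\theta}{\ell_n}\to0 .
\]
Let $f\ge0$ be continuous on $Y$. By \eqref{identity} with $w=fu_n$,
\[
\Big|\int f\,d\theta-\frac1n\sum_xg(m_n(x))f(\pi x^+)\Big|\le\frac1n\sum_xg(m_n(x))\,\nabla(f\circ\pi)(x).
\]
The right-hand side tends to $0$ by the first assertion, because $\nabla(f\circ\pi)(x)\to0$ as $|x|\to\infty$.
\end{proof}

\subsection{Invariance of the lift}

\begin{thm}\label{main}
The measure $\sigma_\G$ is non-atomic and has full support. Let $F:\partial\G\to\partial\G'$ be a quasisymmetric homeomorphism, and construct $\sigma_\G$ and $\sigma_{\G'}$ with the same parameters $\omega$, $a$ and $b$. Then $F_*\sigma_\G$ is equivalent to $\sigma_{\G'}$.
\end{thm}

\begin{proof}
By Proposition \ref{quotient}, we can write $\bar F_*\theta=j\,\theta'$ with $j\in L^1(\theta')$. We first show that $u_n$ and $u_n'$ can be compared outside a set of small measure, uniformly in $n$.

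Put $w_n=(u_n\circ\bar F^{-1})\min(1,j)$, so that $w_n\theta'\le\bar F_*(u_n\theta)$. For $x\in\G'$ we have $m'_{w_n}(x)\le m_n(x_{F^{-1}})$. Lemma \ref{cells} gives $\sum_xg(m'_{w_n}(x))\lesssim n$. By \eqref{stability} for $\G'$,
\[
\int\frac{w_n}{u'_n}\,d\theta'\lesssim1 .
\]
Fix $0<\eps<1$ and let
\[
G'_n=\{w_n\le u_n'/\eps\}\cap\{j\le1/\eps\},\qquad G_n=\bar F^{-1}(G_n').
\]
Markov's inequality gives $\theta'(Y'\setminus G'_n)\lesssim\eps$. Since $j$ is integrable, $\theta(Y\setminus G_n)\le\delta(\eps)$, where $\delta(\eps)$ is independent of $n$ and tends to $0$ with $\eps$. On $G_n'$ we have $j\le\min(1,j)/\eps$, and hence
\begin{equation}\label{compare}
\bar F_*(\one_{G_n}u_n\theta)\le\eps^{-2}u'_n\theta' .
\end{equation}

We now transfer this comparison to the cells. Let $X_n$ be the set of $x\in\G$ such that $\int_{G_n\cap\pi S_x}u_n\,d\theta\ge m_n(x)/2$. By \eqref{identity} with $w=\one_{Y\setminus G_n}u_n$,
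\[
\frac1n\sum_{x\notin X_n}g(m_n(x))\le\frac2n\sum_{x\in\G}\psi(m_n(x))\,m_w(x)=2\,\theta(Y\setminus G_n)\le2\delta(\eps).
\]
For $x\in X_n$, inequality \eqref{compare} gives $m_n(x)\le2\eps^{-2}m'_n(x_F)$, and so
\[
g(m_n(x))\le(2\eps^{-2})^\beta g(m_n'(x_F)).
\]
The map $x\mapsto x_F$ has bounded multiplicity, and $d(Fx^+,(x_F)^+)\to0$ as $|x|\to\infty$. By Lemma \ref{lift}, finite sets of cells do not contribute to the limits. So, for every continuous function $f:Z'\to[0,1]$,
\[
\int f\circ F\,d\sigma_\G\le C\eps^{-2\beta}\int f\,d\sigma_{\G'}+2\delta(\eps).
\]
This inequality extends to indicator functions of open sets by monotone convergence, and then to those of Borel sets by outer regularity. If $\sigma_{\G'}(E)=0$, we get $\sigma_\G(F^{-1}E)\le2\delta(\eps)$ for every $\eps$. Thus $F_*\sigma_\G\ll\sigma_{\G'}$, and equivalence follows by symmetry.

Each point of $Y$ lies in infinitely many sets $\pi S_x$, so $\theta$ has no atoms by \eqref{summable}. By Lemma \ref{lift}, neither has $\sigma_\G$. Finally, the support of $\sigma_\G$ is invariant under $\G$, which acts minimally on $Z$.
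\end{proof}

\begin{rem}
Taking for $F$ the identity shows that, for given $\omega$, $a$ and $b$, the class of $\sigma_\G$ does not depend on the generating set, the visual metric, the cells or the choice of $\theta$.
\end{rem}

\subsection{Application to Loewner boundaries}

We use standard facts on weak upper gradients, for which we refer to \cite{hkst}. A compact Ahlfors $Q$-regular $Q$-Loewner space, with $Q>1$, is quasiconvex and satisfies a $(1,Q)$-Poincar\'e inequality \cite{heinonen-koskela}. Its quasisymmetric images have Hausdorff dimension at least $Q$ \cite[Theorem 15.10]{heinonen}.

\begin{prop}\label{loewner}
Let $d_0$ be a metric on $Z$ which is quasisymmetric to $d$, Ahlfors $Q$-regular and $Q$-Loewner. Then $\sigma_\G$ is equivalent to the $Q$-dimensional Hausdorff measure $\Ha$ of $d_0$.
\end{prop}

\begin{proof}
After a bi-Lipschitz change, we may assume that $d_0$ is geodesic. In this proof, balls, lengths and Lipschitz constants refer to $d_0$, and $r_x$ is the $d_0$-diameter of $S_x$. By quasisymmetry, if $z$ and $x$ are as in (C1), then $S_x$ contains a ball of center $z$ and radius $\gtrsim r_x$. Likewise, every cell contains such a ball centered at $x^+$. As in Lemma \ref{cells}, the cells with $t\le r_x<2t$ have bounded overlap. So a ball $B$ of radius at least $t$ meets $\lesssim\Ha(B)t^{-Q}$ of them.

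It follows that $\nabla f\in\ell^p(\G)$ for every Lipschitz function $f$ and every $p>Q$. Corollary \ref{growth} applies to some $p>a$, so $Q>a$. Also $Q\le D<b$, because the Hausdorff dimension of $(Z,d)$ is at most $D$. Therefore $\sum_tt^{-Q}\varphi(\lambda t)\lesssim\lambda^Q$ for all $\lambda>0$, where $t$ runs over the integer powers of $2$. If $f\in C(Z)$ is $\Lambda$-Lipschitz on the ball $2B$, we obtain
\begin{equation}\label{lip}
\lim_\omega\,n^{-Q}\sum_{x^+\in B}\varphi(n\nabla f(x))\lesssim\Lambda^Q\,\Ha(B).
\end{equation}
By Proposition \ref{positive}, the limit $c=\lim_\omega N(n)/n^Q$ is finite.

Let $f\in\F$ and let $(f_n)$ realize $\E(f)$. For $z\in Z$ and each $k$, choose $x_k\in\G_k$ as in (C1), and let $x(z)$ be the first $x_k$ with $\nabla f_n(x_k)<1/n$. If $k>0$, its predecessor $x_{k-1}$ contributes at least $\varphi(1)$ to $\Phi_n(f_n)$. By (C2), the set $X_n$ of all the $x(z)$ has cardinality $\lesssim1+\Phi_n(f_n)$. Put
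\[
v_n=\max_{x\in X_n}\,(nr_x)^{-1}\one_{S_x},\qquad\text{so that}\qquad\int v_n^Q\,d\Ha\lesssim n^{-Q}\,\#X_n .
\]
A curve starting at $z$ along which $f_n$ varies by $1/n$ leaves $S_{x(z)}$, so the integral of $v_n$ along it is $\gtrsim1/n$. Hence the values of $f_n$ at the ends of a rectifiable curve $\gamma$ differ by at most $C\int_\gamma v_n+1/n$. Let $v$ be the weak limit of $Cv_n$ in $L^Q(\Ha)$ along $\omega$. By the lemmas of Mazur and Fuglede, $v$ is a $Q$-weak upper gradient of $f$. Each cell of $X_n$ contributes $\lesssim n^{-Q}$ to $v_n^Q\Ha$ and meets the cell of its predecessor. So weak lower semicontinuity gives
\begin{equation}\label{gradient}
v^Q\Ha\lesssim c\,\mu[f_n].
\end{equation}

If $f$ is not constant, then $v\ne0$ by the Poincar\'e inequality. So $c>0$ by Theorem \ref{global}. By \eqref{lip}, $\F$ contains all Lipschitz functions. Thus $Y=Z$, and $\sigma_\G=\theta$ by Lemma \ref{lift}. For $f=d_0(z_0,\cdot)$, the Poincar\'e inequality and Lebesgue's differentiation theorem give $v\gtrsim1$ almost everywhere. So $\Ha\ll\theta$ by \eqref{gradient}.

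Conversely, let $f\in\F$ and let $v$ be as above. Let $f^j$ be obtained from the averages of $f$ on balls of radius $2^{-j}$ by a Lipschitz partition of unity at this scale. Then $f^j\to f$ uniformly. If $B$ is a ball of radius $2^{-j}$, the Poincar\'e inequality shows that $f^j$ is $\Lambda$-Lipschitz on $2B$ with $\Lambda^Q\Ha(B)\lesssim\int_{CB}v^Qd\Ha$. By \eqref{lip}, the measure $\mu^j$ of the constant approximation of $f^j$ satisfies $\mu^j(B)\lesssim\int_{CB}v^Qd\Ha$. So a subsequence of $\mu^j$ converges weakly to a measure $\lesssim v^Q\Ha$. Lemma \ref{diagonal} and Proposition \ref{least} give $\nu_f\lesssim v^Q\Ha$, and hence $\theta\ll\Ha$.
\end{proof}

\subsection{Application to one-ended groups}

In this last subsection, local cut points are allowed.

\begin{cor}\label{one-ended}
Let $\G$ be a one-ended hyperbolic group. There is a Borel probability measure on $\partial\G$ whose class is invariant under all quasisymmetric homeomorphisms if and only if $\G$ is not virtually Fuchsian.
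\end{cor}

\begin{proof}
If $\G$ is virtually Fuchsian, then $\partial\G$ is quasisymmetric to the round circle. A measure whose class is invariant under rotations is equivalent to Lebesgue measure. By \cite{beurling-ahlfors}, some quasisymmetric homeomorphism does not preserve this class.

Suppose that $\G$ is not virtually Fuchsian. If $\partial\G$ has no local cut points, we apply Theorem \ref{main}. Otherwise, Bowditch \cite{bowditch} constructs a non-trivial splitting of $\G$ over two-ended subgroups from the topology of $\partial\G$ alone. The limit points of the edge stabilizers of its Bass--Serre tree form a non-empty countable set, which is preserved by every homeomorphism of $\partial\G$. A probability measure carried by this set and charging each of its points has the required property.
\end{proof}

\end{document}
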